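# Noncompactness for the CR Yamabe problem on strictly convex hypersurfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge13$ we construct smooth strictly convex hypersurfaces in $\mathbb C^{n+1}$, not spherical and arbitrarily close to the unit sphere, on which the CR Yamabe equation has blowing-up sequences of solutions with any number of bubbles. Thus the CR analogue of Schoen's compactness conjecture fails for embeddable manifolds, and even the energy of solutions need not be bounded.

## 1. Introduction

Let $(N,H,J)$ be a closed connected strictly pseudoconvex CR manifold of dimension $2n+1$. Fix a contact form $\theta$, with Webster curvature $R$ and volume form $\theta\wedge d\theta^n$. Put
$$L=\Delta_b+cR,\qquad \Delta_bu=-(u_{,\alpha\bar\alpha}+u_{,\bar\alpha\alpha}),\qquad c=\frac n{2n+2}.$$
The form $u^{2/n}\theta$ has Webster curvature $n(n+1)$ exactly when $u$ solves the CR Yamabe equation of Jerison and Lee [JL]:
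$$Lu=g(u),\qquad u>0,\qquad g(u):=\tfrac{n^2}2u_+^{1+2/n}.\tag{1}$$
The compactness problem asks whether the solution set of (1) is compact when $N$ is not the standard sphere.

**Previous results.** In Riemannian geometry, compactness holds through dimension 24 [KMS] and fails from dimension 25 on [B, BM], where even the volumes can be unbounded [GL]. In CR geometry the best known results are the following.

- Afeltra [A] proved compactness for embeddable three-manifolds.
- Afeltra, Ho and Pinamonti [AHP] proved compactness in dimension five under a positive mass hypothesis.
- Afeltra and Pinamonti [AP] constructed blowing-up solutions for a CR structure on $S^3$. An equivariant version is in [AHP].

The last examples use the negative mass of the Rossi spheres, and by [A] they are not embeddable. In dimension at least five every closed strictly pseudoconvex CR manifold is embeddable, by Boutet de Monvel's theorem. To my knowledge, no counterexample was known for an embeddable manifold, or in any dimension above three.

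Let $\mathsf V$ be the volume of the unit sphere $S\subset\mathbb C^{n+1}$ with the contact form $\theta_S=i\bar\partial|\zeta|^2$.

**Theorem 1.** *Let $n\ge13$. Suppose that $(N,H,J_*)$ has positive CR Yamabe constant and is spherical on a nonempty open set $O$. Then every $C^\infty$ neighborhood of $J_*$ contains a smooth, integrable, non-spherical CR structure $J$ on $H$, equal to $J_*$ outside $O$, with the following property. For every $k\ge1$, equation (1) for $(J,\theta)$ has smooth solutions $u_{k,j}$ with*
$$\max_Nu_{k,j}\to\infty,\qquad \int_Nu_{k,j}^{2+2/n}\to k\mathsf V\qquad(j\to\infty).$$
*If $(N,H,J_*)$ is the standard sphere, $J$ can be chosen CR equivalent to a smooth strictly convex hypersurface in $\mathbb C^{n+1}$ arbitrarily $C^\infty$ close to $S$.*

I do not claim that 13 is optimal.

**Method.** The strategy comes from Liao's construction of singular solutions of the boundary Yamabe equation on Euclidean domains [L]. One perturbs the boundary by a polynomial graph and writes the reduced energy as a semidefinite form that is diagonal in spherical harmonics. If the derivative of this form under dilations is indefinite, then two copies of the profile and a generic choice of coefficients give a nondegenerate critical point [L, Lemma 4.1]. The Hessian in the center variables need not be computed. Localized perturbations go back to [B], and we insert them successively as in [HJWXZ, L].

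Graphs suit the CR problem because they can be cut off without losing integrability. The main work is to find the CR form (Section 3) and to prove that its dilation derivative is indefinite (Section 4). For $13\le n\le19$ the last step uses a finite computation with rational numbers.

We use the Folland–Stein embedding and compactness theorems, and the fact that nonzero nonnegative finite-energy weak solutions of $Lu=g(u)$ are smooth and positive [JL, §5]. Throughout, $n\ge13$.

## 2. Graph deformations

Identify the Heisenberg group $\mathbb H=\mathbb C^n\times\mathbb R$ with $\{\operatorname{Re}w=|z|^2\}$ by $w=|z|^2+it$. It carries the standard structure $(H_0,J_0)$ and the form $\theta_0=i\bar\partial(|z|^2-\operatorname{Re}w)$. For $x=(z,t)$ write $|x|=|w|^{1/2}$ and $\langle x\rangle=1+|x|$.

Let $\nabla$ be the left-invariant horizontal gradient, normalized so that $Q_0(u,v):=\int\nabla u\cdot\nabla v=\int v\Delta_bu$. Let $\mathcal S\subset L^{2+2/n}$ be the completion of $C_c^\infty(\mathbb H)$ for $Q_0$.

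For $\vartheta=(s,\xi)$, with $s>0$ and $\xi=(\xi',\xi_0)\in\mathbb H$, set
$$\Lambda_\vartheta(z,w)=(sz+\xi',\ s^2w+2s\,z\cdot\bar\xi'+|\xi'|^2+i\xi_0),\qquad F^\vartheta=s^{-2}F\circ\Lambda_\vartheta .$$
On $\mathbb H$, the map $\Lambda_\vartheta$ is a dilation followed by a left translation.

For real $F\in C_c^\infty(\mathbb H)$, parametrize its graph by $\iota_F(z,t)=(z,|z|^2+F+it)$. Suppose that the graphs of $rF$, $0\le r\le1$, are strictly pseudoconvex. They induce contact distributions $H_r=\ker\theta_r$ on $\mathbb H$.

As in Gray's theorem [G, §2.2], there is a unique vector field $V_r\in H_r$ with $(\partial_r\theta_r+V_r\lrcorner\, d\theta_r)|_{H_r}=0$, and its flow $\Phi_r$ maps $H_0$ to $H_r$. This field depends only on the distributions. It is a smooth function of $r$, $x$ and the 2-jet of $F$, and it vanishes off $\operatorname{supp}F$.

Let $J_F$ be the pullback of the CR structure of the graph by $\iota_F\circ\Phi_1$. It is an integrable structure on the fixed bundle $H_0$, equal to $J_0$ off $\operatorname{supp}F$. If $F\to0$ smoothly with supports in a fixed compact set, then $J_F\to J_0$ smoothly. Since $\Lambda_\vartheta\circ\iota_{F^\vartheta}=\iota_F\circ\Lambda_\vartheta$,
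$$\Lambda_\vartheta^*J_F=J_{F^\vartheta}.\tag2$$

Write the bilinear form of $L$ for $(J_F,\theta_0)$ as
$$Q_F(u,v)=\int(a_F\nabla u\cdot\nabla v+b_Fuv).$$
Let $a_F^{(i)},b_F^{(i)},Q_F^{(i)}$ be the coefficients of $\mu^i$ in the Taylor expansions for $\mu F$. The first two are homogeneous differential polynomials of degree $i$ in $F$, so they are defined for every smooth $F$.

Call $F$ *tame* if $|\nabla^jF|\le C_j\langle x\rangle^{12-j}$ for all $j\geq0$. Polynomials of weight at most 12 are tame, where $z$ has weight one and $t$ has weight two. Fix a cutoff $0\le\chi\le1$, equal to one on $\{|x|\le1\}$ and supported in $\{|x|<2\}$. Put $\chi_\ell=\chi\circ\Lambda_{(1/\ell,0)}$. If $F$ is tame, so is $\chi_\ell F$, uniformly in $\ell\ge1$.

**Lemma 2.** *If $F$ is tame, then $|a_F^{(i)}|+\langle x\rangle^2|b_F^{(i)}|\le C\langle x\rangle^{10i}$ for $i=1,2$. If also $\operatorname{supp}F\subset\{|x|\le2\ell\}$, $\ell\ge1$, and $\mu\ell^{10}$ is small, then $J_{\mu F}$ is defined and*
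$$\Big|a_{\mu F}-\sum_{i<r}\mu^ia_F^{(i)}\Big|+\langle x\rangle^2\Big|b_{\mu F}-\sum_{i<r}\mu^ib_F^{(i)}\Big|\le C(\mu\langle x\rangle^{10})^r\qquad(r=1,2,3).$$
*The constants depend only on $n$ and the $C_j$.*

*Proof.* Fix $x\in\operatorname{supp}F$, and take $s=\langle x\rangle/2$ and $\vartheta=(s,x)$. Then $(\mu F)^\vartheta=\tilde\mu\tilde F$, where $\tilde\mu=\mu s^{10}$ and $\tilde F$ is bounded in every $C^j$ on the unit ball.

For small $\tilde\mu$ the graph is strictly pseudoconvex there, and Gray trajectories starting near $0$ stay in that ball. By smooth dependence for ODEs, $a_{\tilde\mu\tilde F}(0)$ and $b_{\tilde\mu\tilde F}(0)$ are smooth in $\tilde\mu$ with bounded derivatives. By (2) they equal $a_{\mu F}(x)$ and $s^2b_{\mu F}(x)$. Taylor's formula gives the claims. ∎

## 3. The reduced energy

Write $\zeta=(\zeta',\zeta_0)\in\mathbb C^n\times\mathbb C$. The Cayley transform
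$$z=\frac{\zeta'}{1-\zeta_0},\qquad w=\frac{1+\zeta_0}{1-\zeta_0},\qquad\operatorname{Re}w-|z|^2=\frac{1-|\zeta|^2}{|1-\zeta_0|^2}\tag3$$
gives $\theta_S=U^{2/n}\theta_0$ with $U=(2/|1+w|)^n$. Multiplication by $U$ identifies the Folland–Stein space of $S$ with $\mathcal S$. The bubbles $U_\vartheta=s^{-n}U\circ\Lambda_\vartheta^{-1}$ solve $\Delta_bU_\vartheta=g(U_\vartheta)$. Put
$$\mathcal L_\vartheta(u,v)=Q_0(u,v)-\int g'(U_\vartheta)uv .$$

Let $\mathscr H_{pq}$ be the spherical harmonics of bidegree $(p,q)$. On this space the Reeb field acts by $i(p-q)$ and $\Delta_b$ acts by $2pq+n(p+q)$ [F]. Hence $\mathcal L_{(1,0)}$ corresponds to $\Delta_b-n$, with eigenvalues
$$D_{pq}=2pq+n(p+q-1).$$
These vanish only when $p+q=1$. So the kernel $\mathcal K_\vartheta$ of $\mathcal L_\vartheta$ is spanned by the $2n+2$ parameter derivatives $\partial_aU_\vartheta$, and $\mathcal L_\vartheta$ is invertible on $\mathcal K_\vartheta^\perp$.

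Let $V$ be $U_\vartheta$ or a parameter derivative of it. Locally uniformly in $\vartheta$ we have $|V|\le CU_\vartheta$ and $|\nabla^jV|\le C_j\langle x\rangle^{-2n-j}$. Since $n>10$,
$$\langle x\rangle^{10}\nabla V\in L^2,\qquad \langle x\rangle^9V\in L^2,\qquad\langle x\rangle^8V\in L^{(2n+2)/(n+2)}.\tag4$$
For tame $F$, Lemma 2 and (4) show that $Q_F^{(1)}(V,\cdot)\in\mathcal S^*$ and that $Q_F^{(2)}$ converges on pairs of such $V$.

Define $\psi_\vartheta\in\mathcal K_\vartheta^\perp$ by $\mathcal L_\vartheta(\psi_\vartheta,\cdot)=-Q_F^{(1)}(U_\vartheta,\cdot)$ on $\mathcal K_\vartheta^\perp$. The reduced energy is
$$\mathcal C(F;\vartheta)=\tfrac12Q_F^{(2)}(U_\vartheta,U_\vartheta)+Q_F^{(1)}(U_\vartheta,\psi_\vartheta)+\tfrac12\mathcal L_\vartheta(\psi_\vartheta,\psi_\vartheta).$$
Finally, put $\hat F=|1-\zeta_0|^2F$ and $B_{pq}=q(q-1)(p+n)(p+n+1)$, and define the nonnegative form
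$$\mathcal G(F)=\sum_{p,q\ge2}\frac{B_{pq}B_{qp}}{D_{pq}}\,\|\hat F_{pq}\|^2_{L^2(S)}.$$

**Proposition 3.** *For tame $F$, the functional $Q_F^{(1)}(U_\vartheta,\cdot)$ vanishes on $\mathcal K_\vartheta$, and $\mathcal C(F;\vartheta)=-\frac{c^2}2\mathcal G(F^\vartheta)$.*

*Proof.* By (2) we may take $\vartheta=(1,0)$. First let $F$ have compact support, and regard $J_{\mu F}$ as a structure on $S$ with the fixed form $\theta_S$. Dots denote $\mu$-derivatives.

*Variation of the curvature* (compare [ACMY]). Choose coframes with
$$d\theta_S=i\theta^\alpha\wedge\theta^{\bar\alpha},\qquad d\theta^\alpha=\theta^\beta\wedge\omega_\beta{}^\alpha+A_{\bar\alpha\bar\beta}\,\theta_S\wedge\theta^{\bar\beta},\qquad\dot\theta^\alpha=E_{\bar\alpha\bar\beta}\theta^{\bar\beta}.$$
Here $E$ is symmetric. Differentiating the second equation gives $\dot A_{\bar\alpha\bar\beta}=E_{\bar\alpha\bar\beta,0}$ and
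$$\dot\omega_\alpha{}^\alpha=2i\operatorname{Im}\big(E_{\bar\alpha\bar\beta,\alpha}\theta^{\bar\beta}+A_{\bar\alpha\bar\beta}E_{\alpha\beta}\,\theta_S\big).$$
Since $R\,\theta_S\wedge d\theta_S^n=in\,d\omega_\alpha{}^\alpha\wedge\theta_S\wedge d\theta_S^{n-1}$, we get
$$\dot R=2\operatorname{Re}\big(E_{\bar\alpha\bar\beta,\alpha\beta}+inA_{\bar\alpha\bar\beta}E_{\alpha\beta}\big).$$
The torsion vanishes at $\mu=0$, so there
$$\dot R=2\operatorname{Re}E_{\bar\alpha\bar\beta,\alpha\beta},\qquad\int\ddot R=2\operatorname{Re}\int in\,E_{\bar\alpha\bar\beta,0}E_{\alpha\beta}.\tag5$$

*A potential for $E$.* The structures are induced by embeddings $\zeta+\mu Y+O(\mu^2)$ of $S$. Put $\varphi=Y\cdot\bar\zeta$. By (3), $\varphi+\bar\varphi=-\hat F$.

To first order these embeddings are annihilated by $Z_{\bar\beta}-\mu E_{\bar\alpha\bar\beta}Z_\alpha$, where $Z_\alpha$ is the dual frame. Hence $Y_{,\bar\beta}=E_{\bar\alpha\bar\beta}\zeta_{,\alpha}$. On the sphere, $\zeta_{,\alpha}\cdot\bar\zeta=0$, $\zeta_{,\alpha}\cdot\bar\zeta_{,\bar\beta}=\delta_{\alpha\beta}$ and $\bar\zeta_{,\bar\alpha\bar\beta}=0$. Differentiating $\varphi$ twice therefore gives $E_{\bar\alpha\bar\beta}=\varphi_{,\bar\alpha\bar\beta}$.

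By Schur's lemma, $\varphi\mapsto\varphi_{,\bar\alpha\bar\beta\alpha\beta}$ is a scalar on $\mathscr H_{pq}$, equal to $\|\varphi_{,\bar\alpha\bar\beta}\|^2/\|\varphi\|^2$. For the test function $\zeta_1^p\bar\zeta_2^q$, the integrand in the numerator is
$$q^2(q-1)^2|\zeta_1|^{2p}|\zeta_2|^{2q-4}(1-|\zeta_2|^2)^2.$$
A beta integral shows that the scalar is $B_{pq}$.

*The quadratic term.* For each $(p,q)$ abbreviate $B=B_{pq}$, $B'=B_{qp}$, $D=D_{pq}$, $x=\varphi_{pq}$ and $y=(\bar\varphi)_{pq}$. Then $\|y\|=\|\varphi_{qp}\|$, and direct expansion gives $B-B'=(n+1)(q-p)D$. By (5) and symmetrization in $p,q$,
$$\dot R_{pq}=Bx+B'y,\qquad\int\ddot R=n\sum(q-p)\big(B\|x\|^2-B'\|y\|^2\big).$$
In particular $\dot R_{pq}=0$ for $p+q\le1$. This proves the first assertion, since $Q_F^{(1)}(U,Uv)=c\int_S\dot Rv$. Using $n=2(n+1)c$ and summing over $p+q\ge2$,
$$\begin{aligned}\mathcal C&=\frac c4\int\ddot R-\frac{c^2}2\sum\frac{\|\dot R_{pq}\|^2}D\\&=\frac{c^2}2\sum\frac{(B-B')(B\|x\|^2-B'\|y\|^2)-\|Bx+B'y\|^2}D\\&=-\frac{c^2}2\sum\frac{BB'}D\|x+y\|^2=-\frac{c^2}2\mathcal G(F).\end{aligned}$$

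*Tame $F$.* By (4) and dominated convergence, the first assertion passes from $\chi_\ell F$ to $F$, and $\mathcal C(\chi_\ell F)\to\mathcal C(F)$. For the same reason $\mathcal C(\chi_\ell F-\chi_{\ell'}F)\to0$ as $\ell,\ell'\to\infty$. Thus $\chi_\ell F$ is Cauchy for $\mathcal G$. Since $\widehat{\chi_\ell F}\to\hat F$ in $L^2(S)$, Fatou's lemma gives $\mathcal G(F-\chi_\ell F)\to0$. ∎

The equation for $\psi_\vartheta$ therefore holds on all of $\mathcal S$, and the expression defining $\mathcal C$ is stationary in $\psi_\vartheta$. With $Z=\partial_aU_\vartheta$, this gives
$$\partial_a\mathcal C(F;\vartheta)=Q_F^{(2)}(U_\vartheta,Z)+Q_F^{(1)}(Z,\psi_\vartheta)-\tfrac12\int g''(U_\vartheta)Z\psi_\vartheta^2.\tag6$$

## 4. The dilation form is indefinite

Let $P(z)$ be a real harmonic polynomial of bidegree $(2,2)$, and let $\phi(w,\bar w)$ be a polynomial of degree at most four. Then $P\phi$ is tame, and
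$$(P\phi)^{(s,0)}=P\,s^{2X}\phi,\qquad X=1+w\partial_w+\bar w\partial_{\bar w}.$$
We seek a real $\phi$ with $\mathcal G(P\phi,PX\phi)<0$.

### 4.1 A lattice model

Write $(a)_i$ and $a^{\underline i}$ for rising and falling factorials. Put
$$M=n+4,\qquad\varepsilon=\frac2M,\qquad\gamma=3-2\varepsilon,\qquad r_k=\frac{(3)_k}{(n+2)_k}.$$
Telescoping gives $\sum_{k\ge j}r_k=r_j\frac{n+1+j}{n-2}$ and $\sum kr_k=\frac3{n-3}\sum r_k$. Hence
$$Z_n^{-1}(k+l+M)\,r_kr_l,\qquad Z_n=\frac{(n+1)^2(n+3)}{(n-2)(n-3)},$$
is a probability measure on pairs of integers $k,l\ge0$. Denote its expectation by $\mathbb E$. Set $\eta=k+l+\varepsilon kl$, so that $D_{k+2,l+2}=M(\eta+\gamma)$.

**Lemma 4.** *There is a linear bijection $\phi\mapsto\Pi_\phi$ from the polynomials of degree at most four in $w,\bar w$ to those of degree at most four in $\eta$ and $k-l$, such that, for some $C_n>0$,*
$$\mathcal G(P\phi,P'\phi')=C_n\langle P,P'\rangle_{L^2(S^{2n-1})}\ \mathbb E\frac{\Pi_\phi\overline{\Pi_{\phi'}}}{\eta+\gamma}.\tag7$$
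*Real polynomials in $\eta$ correspond to real $\phi$ that are even in $t$. The operator $X$ corresponds to*
$$X\Pi=\frac{(k+1)(k+M)\Pi(k+1,l)-k(k+M-1)\Pi(k-1,l)+\text{(the same in $l$)}}{2(k+l+M)}.\tag8$$

*Proof.* Use the basis $\phi_{ij}=(\frac{1+w}2)^i(\frac{1+\bar w}2)^j$, and write $m=i+j$. By (3),
$$\widehat{P\phi_{ij}}=P(\zeta')h_{ij}(\zeta_0),\qquad h_{ij}=(1-\zeta_0)^{-1-i}(1-\bar\zeta_0)^{-1-j}.$$
On functions $P(\zeta')h(\zeta_0)$, the inner product of $L^2(S)$ is a constant times $\langle P,P'\rangle$ times the inner product on the unit disc with weight $(1-|\zeta_0|^2)^\alpha$, where $\alpha=M-1$. An orthogonal basis on the disc is
$$R_{kl}=(-1)^{k+l}(1-|\zeta_0|^2)^{-\alpha}\,\bar\partial^k\partial^l(1-|\zeta_0|^2)^{\alpha+k+l}.$$

We have $PR_{kl}\in\mathscr H_{k+2,l+2}$. Indeed, the top harmonic components of the functions $P\zeta_0^k\bar\zeta_0^l$ are mutually orthogonal and have the form $P\cdot(\zeta_0^k\bar\zeta_0^l+\text{lower terms})$.

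Integration by parts and Gauss's formula
$$\int_{|\zeta|<1}(1-\zeta)^{-a}(1-\bar\zeta)^{-b}(1-|\zeta|^2)^\beta=\frac{\pi\,\Gamma(\beta+1)\Gamma(\beta+2-a-b)}{\Gamma(\beta+2-a)\Gamma(\beta+2-b)}$$
give
$$\langle h_{ij},R_{kl}\rangle=\frac{\pi(1+i)_k(1+j)_l(\alpha+k+l)!\,\Gamma(\alpha-m)}{(\alpha+l-i)!\,(\alpha+k-j)!},$$
$$\|R_{kl}\|^2=\frac{\pi\,k!\,l!\,(\alpha+k+l)!^2}{(\alpha+k)!\,(\alpha+l)!\,(k+l+M)}.$$
Define the image of $\phi_{ij}$ to be
$$\Pi_{ij}=\frac{\langle h_{ij},R_{kl}\rangle}{\langle h_{00},R_{kl}\rangle}=\frac{(k+1)_i(l+M-1)^{\underline i}\,(l+1)_j(k+M-1)^{\underline j}}{i!\,j!\,(M-2)^{\underline m}}.$$
The quantity $B_{k+2,l+2}B_{l+2,k+2}|\langle h_{00},R_{kl}\rangle|^2/\|R_{kl}\|^2$ is a constant multiple of $(k+l+M)r_kr_l$. This proves (7).

Each factor $(k+r)(l+M-r)$ or $(l+r)(k+M-r)$ is affine in $\eta$ and $k-l$. So $\Pi_{ij}$ has degree at most $m$ in these variables. The map is injective because the $R_{kl}$ are complete, and hence bijective by dimension. It preserves real coefficients, and exchanging $w,\bar w$ corresponds to exchanging $k,l$. This gives the reality statement.

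For $\Pi=\Pi_{ij}$, the first two terms in the numerator of (8), divided by $\Pi_{ij}$, equal
$$2(m+1)k+(2i+1)M+(j-i)(m+1)-(M-1-m)\Big(\frac{i^2}{k+i}+\frac{j^2}{k+M-j}\Big).$$
Add the terms in $l$ and use $\Pi_{i-1,j}/\Pi_{ij}=\frac{i(M-1-m)}{(k+i)(l+M-i)}$. The right side of (8) becomes $(m+1)\Pi_{ij}-\frac i2\Pi_{i-1,j}-\frac j2\Pi_{i,j-1}$, which is the image of $X\phi_{ij}$. ∎

### 4.2 Moments

Define
$$e_{ij}=\frac{k^{\underline i}(l+M)_i\ l^{\underline j}(k+M)_j}{(M)_{i+j}}\ge0,\qquad\rho=e_{11}.$$

**Lemma 5.** *For $m=i+j\le n-4$,*
$$\eta\,e_{ij}=(1+j\varepsilon)e_{i+1,j}+(1+i\varepsilon)e_{i,j+1}+(m+ij\varepsilon)e_{ij},\qquad\mathbb E\,e_{ij}=\frac{i!\,j!\,(3)_i(3)_j}{(n-4)^{\underline m}}.\tag9$$

*Proof.* The first identity follows from $(M+m)e_{i+1,j}=(k-i)(l+M+i)e_{ij}$ and its analogue in $j$.

For the second, let $m<n-4$ and consider the quadratic polynomial
$$p_{ij}(k)=(k+1)(k+3)(k+M+j)-(k-i)(k+M-1)(k+M-3).$$
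The sum $\sum_kr_kk^{\underline i}(k+M)_j\,p_{ij}(k)$ telescopes to zero. Using $p_{ji}(l)=p_{ij}(-M-l)$, one finds
$$\begin{aligned}&(l+M+i)p_{ij}(k)+(k-i)p_{ji}(l)\\&\qquad=(k+l+M)\big[(i+1)(i+3)(M+m)-(n-4-m)(k-i)(l+M+i)\big].\end{aligned}$$
Multiply by $r_kr_le_{ij}$ and sum. This gives $(n-4-m)\mathbb E\,e_{i+1,j}=(i+1)(i+3)\mathbb E\,e_{ij}$. Induction and symmetry finish the proof. ∎

Now let $\Pi$ be a polynomial in $\eta$ of degree at most four. Put $x=1+\varepsilon k$, $y=1+\varepsilon l$, $Y=xy=1+\varepsilon\eta$ and $Y_1=Y^2-Y+1$.

The shifts in $k$ in (8) change $\eta$ by $\pm y$, with coefficients $x/\varepsilon\pm(x^2-1+\varepsilon)/\varepsilon^2$. The denominator is $2(x+y)/\varepsilon$. Also $x^2-xy+y^2=Y_1-2\varepsilon^2(2+\varepsilon)\rho$. Taylor's formula therefore gives $X\Pi=\sigma(\eta)+\rho\,\tau(\eta)$, where
$$\begin{aligned}\sigma&=\Pi+(\eta+1)\Pi'+\frac Y2\Pi''+\frac{\eta+Y_1}6\Pi'''+\frac{YY_1}{24}\Pi'''',\\ \tau&=\varepsilon(2+\varepsilon)\Big(\frac{1-\varepsilon}3\Pi'''-\frac{\varepsilon Y}{12}\Pi''''\Big).\end{aligned}\tag{10}$$

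### 4.3 The sign

**Proposition 6.** *We have $\mathbb E\big[\Pi\,X\Pi/(\eta+\gamma)\big]<0$ for*
$$\Pi=\begin{cases}\eta^2-5\eta+3,&n\ge18,\\(\eta^2-5\eta+3)(13-\eta),&14\le n\le17,\\(\eta^2-5\eta+3)(13-\eta)(45-\eta),&n=13.\end{cases}$$

*Proof.* Formula (10) gives the following.

- For the quadratic, $\sigma=3\eta^2-(8-\varepsilon)\eta-1$ and $\tau=0$.
- For the cubic, $\sigma=-4\eta^3+(51-3\varepsilon-\varepsilon^2)\eta^2-(104-17\varepsilon)\eta-12$ and $\tau=-2\varepsilon(1-\varepsilon)(2+\varepsilon)$.
- For the quartic,
$$\begin{aligned}\sigma&=5\eta^4-(248-6\varepsilon-4\varepsilon^2-\varepsilon^3)\eta^3+(2455-185\varepsilon-61\varepsilon^2)\eta^2-(4690-817\varepsilon)\eta-528,\\ \tau&=2\varepsilon(2+\varepsilon)\big[(4-4\varepsilon-\varepsilon^2)\eta-63+62\varepsilon\big].\end{aligned}$$

*The case $n\ge20$.* Here $\varepsilon\le1/12$. Comparing the values at $\eta=0,1,2$ and the two leading coefficients gives
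$$\frac{\Pi\sigma}{\eta+\gamma}=-\frac3\gamma(1-\eta)+\beta_1\eta+\beta_2\eta^{\underline2}+\Big(3-\frac{\beta_3}{\eta+\gamma}\Big)\eta^{\underline3},$$
where
$$\beta_1=\frac{6-\varepsilon}{4-2\varepsilon}<1.55,\qquad\beta_2=\frac32-\beta_1-\frac3{2\gamma}\in[-0.58,-0.5],\qquad\beta_3=23-7\varepsilon+\beta_2>21.8.$$
Since $\mathbb E\eta=6/(n-4)\le3/8$, the first two terms together have negative expectation.

By (9), $\eta^{\underline2}$ is a nonnegative combination of the $e_{ij}$ with $m=2$, and $\eta^{\underline3}$ is a nonnegative combination of those with $m=2,3$. Moreover (9) gives
$$\mathbb E[\eta e_{ij}]=\Big(m+\frac{m^2+4m+6+3\varepsilon m}{n-4-m}\Big)\mathbb E\,e_{ij}.$$
Hence
$$\mathbb E\eta^{\underline3}=\frac{18+6\varepsilon}{n-6}\,\mathbb E\eta^{\underline2}<\frac32\,\mathbb E\eta^{\underline2},\qquad\mathbb E[(\eta+\gamma)\eta^{\underline3}]\le8.14\,\mathbb E\eta^{\underline3}.$$
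By Cauchy–Schwarz, $\mathbb E[\eta^{\underline3}/(\eta+\gamma)]\ge\mathbb E\eta^{\underline3}/8.14$. Since $3-21.8/8.14<1/3$, the last two terms have expectation at most $(-\frac12+\frac13\cdot\frac32)\mathbb E\eta^{\underline2}=0$.

*The cases $13\le n\le19$.* Divide polynomials:
$$\Pi\sigma=(\eta+\gamma)S_1+K,\qquad\Pi\tau=(\eta+\gamma)S_2-K'.$$
The expectation in question equals $Kh-K'h'-T$, where
$$h=\mathbb E\frac1{\eta+\gamma},\qquad h'=\mathbb E\frac\rho{\eta+\gamma},\qquad T=-\mathbb E[S_1+\rho S_2].$$
The number $T$ is rational and is computed from (9). By Cauchy–Schwarz,
$$h'\ge h'_-:=\frac{(\mathbb E\rho)^2}{\mathbb E[\rho(\eta+\gamma)]}.$$
The function $\kappa(k,l)=\dfrac{k+l+M}{2kl+M(k+l)+3M-4}$ decreases in each variable. Therefore
$$h\le h_+:=\frac M{Z_n}\sum_{k,l=0}^8\tilde r_k\tilde r_l\,\kappa(k,l),\qquad\tilde r_k=r_k\ \ (k<8),\qquad\tilde r_8=\frac{n+9}{n-2}\,r_8.$$

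It suffices to check that $K>0$, $K'\ge0$ and $h_+<(T+K'h'_-)/K$. The table does this. Its last two columns are strict bounds, and the other entries are rounded values.

| $n$ | $K$ | $K'$ | $T$ | $h'_-$ | $\frac{T+K'h'_-}K>$ | $h_+<$ |
|---|---|---|---|---|---|---|
| 13 | 668443033 | 600602.3 | 208002793 | 0.01681 | 0.311190 | 0.311178 |
| 14 | 290470.18 | 161.888 | 91172.41 | 0.01406 | 0.313886 | 0.313880 |
| 15 | 294489.83 | 154.837 | 93104.74 | 0.01193 | 0.31616 | 0.31610 |
| 16 | 298144.34 | 148.354 | 94817.78 | 0.01024 | 0.31803 | 0.31793 |
| 17 | 301481.07 | 142.378 | 96350.17 | 0.00888 | 0.31959 | 0.31946 |
| 18 | 1129.3840 | 0 | 362.3001 | not needed | 0.32079 | 0.32076 |
| 19 | 1138.3933 | 0 | 366.5512 | not needed | 0.32198 | 0.32188 |

For checking, here are the intermediate values for $n=13$.

- $\mathbb E\eta^{\underline r}$ for $r=1,\dots,7$: $\ 2/3,\ 0.946078431,\ 2.528175976,\ 11.72418656,\ 91.2144525,\ 1182.57023,\ 26320.5933$.
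- $\mathbb E[\rho\eta^{\underline r}]$ for $r=0,\dots,4$: $\ 1/8,\ 0.5840336,\ 3.1040534,\ 22.696025,\ 257.91876$.
- $\sum_k\tilde r_k\kappa(k,l)$ for $l=0,\dots,8$: $\ 0.4340726,\ 0.3405914,\ 0.285636,\ 0.24943,\ 0.22376,\ 0.20461,\ 0.18977,\ 0.17794,\ 0.16828$.
- $M/Z_n=935/1568$. ∎

## 5. A nondegenerate critical point

Let $P_1=|z_1|^4-4|z_1|^2|z_2|^2+|z_2|^4$, and let $P_2$ be the same polynomial in $z_3,z_4$. These are harmonic, orthogonal and of equal norm. Let $\mathcal V$ be the real vector space of all $f=P_1\phi_1+P_2\phi_2$, where each $\phi_i$ is a real polynomial of degree at most four in $|z|^2$ and $t$, even in $t$.

**Proposition 7.** *There is $f\in\mathcal V$ with nonzero weight-four part such that $(1,0)$ is a nondegenerate critical point of $\mathcal C(f;\cdot)$.*

*Proof.* We follow the selection argument of [L]. By Proposition 3 it suffices to study $\mathcal E_f(\vartheta)=\mathcal G(f^\vartheta)$.

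Both $f$ and $\mathcal G$ are invariant under rotation of each $z_j$ and under $(z,t)\mapsto(\bar z,-t)$. So at $(1,0)$ the $\xi$-gradient of $\mathcal E_f$ vanishes and the Hessian is diagonal. Consider the following quadratic forms in $f$, with derivatives taken at $(1,0)$:
$$\mathcal D=\partial_{\log s}\mathcal E_f,\qquad\mathcal H_*=\partial^2_{\log s}\mathcal E_f,\qquad\mathcal H_0=\partial^2_{\xi_0}\mathcal E_f,\qquad\mathcal H_j=\partial_{\xi_j}\partial_{\bar\xi_j}\mathcal E_f\quad(1\le j\le n).$$
We need a zero of $\mathcal D$ at which none of $\mathcal H_*,\mathcal H_0,\dots,\mathcal H_n$ and $\phi_1(0)^2+\phi_2(0)^2$ vanishes.

By (7), $\mathcal D$ is the direct sum of two copies of $4\mathcal G(P_1\phi,P_1X\phi)$. This form is positive at $\phi=1$ and takes a negative value by Proposition 6. So $\mathcal D$ is indefinite of rank at least four, and hence is an irreducible polynomial.

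An irreducible real polynomial that changes sign divides every polynomial vanishing on its real zero set [BCR, Theorem 4.5.1]. Apply this to the product of the listed forms. It remains to show that none of them is a scalar multiple of $\mathcal D$.

The form $\phi_1(0)^2+\phi_2(0)^2$ is nonzero and semidefinite, so it is not such a multiple. Neither is $\mathcal H_*$, because $\mathcal H_*/\mathcal D$ equals $4$ at $P_1$ and $8$ at $P_1|z|^2$.

Every monomial of $P_1(z+\xi')-P_1(z)$ has degree at most one in $z$ or in $\bar z$. By (3), the transform $\hat F$ of such a monomial $F$ is a holomorphic function times an affine function of $\bar\zeta$, or the conjugate of such a product. It has no component with $p,q\ge2$. Thus translations fix $P_1$ modulo the kernel of $\mathcal G$.

It follows that $\mathcal H_j(P_1)=0<\mathcal D(P_1)$ for $0\le j\le n$. So it suffices to show that $\mathcal H_j\not\equiv0$. By polarization,
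$$\mathcal H_0(P_1,P_1t^2)=2\mathcal G(P_1)>0,\qquad\mathcal H_j(P_1,P_1|z|^2)=\mathcal G\big(P_1,\partial_j\bar\partial_j(P_1|z|^2)\big)\quad(j\ge1).$$

The polynomials of bidegree $(2,2)$ form a multiplicity-free $U(n)$-module, and $\mathcal G$ is $U(n)$-invariant. On this module $\mathcal G(P_1,\cdot)$ is therefore a positive multiple of the Fischer product with $P_1$. This is the product for which $\partial_j,\bar\partial_j$ are adjoint to multiplication by $z_j,\bar z_j$. Now
$$\partial_j\bar\partial_j(P_1|z|^2)=P_1+z_j\partial_jP_1+\bar z_j\bar\partial_jP_1+|z|^2\partial_j\bar\partial_jP_1 .$$
Since $P_1$ is harmonic, the Fischer product of this with $P_1$ is $\|P_1\|^2+\|\partial_jP_1\|^2+\|\bar\partial_jP_1\|^2>0$. ∎

## 6. Inserting bubbles

Fix $f$ as in Proposition 7, and a closed ball $\Theta$ about $(1,0)$ containing no other critical point of $\mathcal C(f;\cdot)$. Let $\mathcal S(N)$ be the Folland–Stein energy space of $(N,H)$, with a fixed norm. Let $Q[J]$ be the bilinear form of $L$ for $(J,\theta)$.

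Assume that $Q[J]$ is coercive, and that $(J,\theta)=(J_0,\theta_0)$ on an open set identified with $\Omega\subset\mathbb H$. Fix gauge balls $B(x_i,8r)$, $1\le i\le k_0$, with disjoint closures in $\Omega$. For small $\lambda>0$ put
$$\mu=\lambda^{11},\qquad\ell=r/\lambda.$$
On the $i$th ball use the coordinate $y$ given by $x=\Lambda_{(\lambda,x_i)}y$. Define $F_\lambda(x)=\mu\lambda^2(\chi_\ell f)(y)$ there, and $F_\lambda=0$ elsewhere.

Since $f$ has weight at most 12, $F_\lambda=O(\lambda)$ in every $C^j$. Let $J_\lambda$ be $J_{F_\lambda}$ on $\Omega$ and $J$ elsewhere. Then $J_\lambda\to J$ smoothly.

**Proposition 8.** *Given $\delta>0$, the following holds for all small $\lambda$. Let $J'$ be any strictly pseudoconvex CR structure on $(N,H)$ with $\|Q[J']-Q[J_\lambda]\|\le\mu^3$. Then for each $1\le k\le k_0$, equation (1) for $J'$ has a smooth solution with $\max u>1/\delta$ and $|\int u^{2+2/n}-k\mathsf V|<\delta$.*

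*Proof.* Let $I$ be the functional on $\mathcal S(N)$ with $I'(u)\varphi=Q[J'](u,\varphi)-\int g(u)\varphi$. Using the $i$th coordinate $y$, define
$$(T_iV)(x)=\lambda^{-n}(\chi_{2\ell}V)(y),\qquad(T_i'\varphi)(y)=\lambda^n\chi_{4\ell}(y)\varphi(x).$$
By the Sobolev inequality, $T_i:\mathcal S\to\mathcal S(N)$ and $T_i':\mathcal S(N)\to\mathcal S$ are uniformly bounded. Also $\chi_{2\ell}V\to V$ uniformly on compact subsets of $\mathcal S$.

For $(\vartheta_1,\dots,\vartheta_k)\in\Theta^k$ set
$$W=\sum_{i\le k}T_iU_{\vartheta_i},\qquad Z_{ia}=T_i\partial_aU_{\vartheta_i},\qquad\Psi=\sum_{i\le k}T_i\psi_{\vartheta_i},$$
where $\psi_\vartheta$ is the correction for $f$. Terms with different $i$ have disjoint supports. Let $\mathcal Z^\perp$ be the $Q[J]$-orthogonal complement of the $Z_{ia}$. The Gram matrix of the $Z_{ia}$ is uniformly invertible. All estimates below are uniform in the parameters and in $J'$.

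*Step 1: the errors.* By (2), in the coordinate $y$ the form $Q[J_\lambda]$ is $Q_{\mu\chi_\ell f}$. Lemma 2 applies because $\mu\ell^{10}\to0$. With (4) and dominated convergence it gives, for $V=U_\vartheta$ or $\partial_aU_\vartheta$,
$$\begin{aligned}(Q_{\mu\chi_\ell f}-Q_0)(V,\cdot)&=\mu Q_f^{(1)}(V,\cdot)+o(\mu)\quad\text{in }\mathcal S^*,\\(Q_{\mu\chi_\ell f}-Q_0)(U_\vartheta,\partial_aU_\vartheta)&=\mu^2Q_f^{(2)}(U_\vartheta,\partial_aU_\vartheta)+o(\mu^2).\end{aligned}$$
In the second line the linear term vanishes exactly, by Proposition 3 applied to $\chi_\ell f$.

The cutoff error $\Delta_b(\chi_{2\ell}U_\vartheta)-g(\chi_{2\ell}U_\vartheta)$ and its $\vartheta$-derivatives are supported in $2\ell\le|y|\le4\ell$ and are $O(\lambda^{2n+2})$. Their norms in $\mathcal S^*$ are $O(\lambda^n)=o(\mu)$. Their pairings with $\chi_{2\ell}\partial_aU_\vartheta$ are $O(\lambda^{2n})=o(\mu^2)$. Together with the equation for $\psi_\vartheta$, this yields
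$$I'(W)+\mu I''(W)\Psi=o(\mu),\tag{11}$$
$$I''(W)Z_{ia}=\mu Q_f^{(1)}(\partial_aU_{\vartheta_i},T_i'\,\cdot)+o(\mu),\tag{12}$$
$$I'(W)Z_{ia}=\mu^2Q_f^{(2)}(U_{\vartheta_i},\partial_aU_{\vartheta_i})+o(\mu^2).\tag{13}$$
The first two hold in $\mathcal S(N)^*$.

*Step 2: $I''(W)$ is uniformly invertible on $\mathcal Z^\perp$.* Since it is symmetric, a lower bound suffices. Suppose there are $\lambda\to0$, convergent parameters, and unit vectors $\varphi_\lambda\in\mathcal Z^\perp$ with $I''(W)\varphi_\lambda\to0$ on $\mathcal Z^\perp$. By (12), $I''(W)\varphi_\lambda\to0$ on all of $\mathcal S(N)$.

Every weak limit of $T_i'\varphi_\lambda$ then lies in both $\mathcal K_{\vartheta_i}$ and $\mathcal K_{\vartheta_i}^\perp$, so it is zero. Since $g'(U_\vartheta)\in L^{n+1}$, local compactness gives $\int g'(W)\varphi_\lambda^2\to0$. Hence $Q[J](\varphi_\lambda,\varphi_\lambda)\to0$, contradicting coercivity.

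*Step 3: the projected equation.* Put $\mathcal N(v)=g(W+v)-g(W)-g'(W)v$. As $g'$ is Hölder continuous with exponent $2/n$,
$$\|\mathcal N(v)-\mathcal N(\tilde v)\|_{\mathcal S(N)^*}\le C(\|v\|+\|\tilde v\|)^{2/n}\|v-\tilde v\|.$$
The contraction principle gives $v\in\mathcal Z^\perp$, continuous in the parameters, with $\|v\|\le C\mu$ and $I'(W+v)=0$ on $\mathcal Z^\perp$. The distance from $\Psi$ to $\mathcal Z^\perp$ is $o(1)$. So (11) and Step 2 give $v=\mu\Psi+o(\mu)$.

*Step 4: the reduced equation.* We have
$$I'(W+v)Z_{ia}=I'(W)Z_{ia}+I''(W)(Z_{ia},v)-\int\mathcal N(v)Z_{ia}.$$
Recall that $|Z_{ia}|\le CW$. Treating the cases $|v|\le W/2$ and $|v|>W/2$ separately shows that, where $W>0$,
$$\big|\mathcal N(v)-\tfrac12g''(W)v^2\big|\,|Z_{ia}|\le C|v|^{2+2/n}.$$
The right side has integral $o(\mu^2)$. After rescaling, $g''(W)Z_{ia}$ becomes $\chi_{2\ell}^{2/n}g''(U_{\vartheta_i})\partial_aU_{\vartheta_i}$, which converges in $L^{n+1}$. Thus (12), (13) and (6) give
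$$\mu^{-2}I'(W+v)Z_{ia}\longrightarrow\partial_a\mathcal C(f;\vartheta_i)\qquad\text{uniformly on }\Theta^k.$$

The limit map has Brouwer degree $\pm1$ on $\Theta^k$. For small $\lambda$ there are therefore parameters for which $u=W+v$ satisfies $I'(u)=0$. Testing with the negative part of $u$ and using coercivity gives $u\ge0$. Hence $u$ is smooth and positive.

Since $\|v\|\to0$, we have $\int u^{2+2/n}\to k\mathsf V$. The integral over $B(x_1,\lambda)$ stays bounded below, so $\max u\ge C^{-1}\lambda^{-n}$. ∎

**Proof of Theorem 1.** A conformal change of $\theta$ does not affect the conclusion. So assume $(J_*,\theta)=(J_0,\theta_0)$ on a bounded Heisenberg chart $\Omega\Subset O$. Positivity of the Yamabe constant means that $Q[J_*]$ is coercive. Choose nonempty open sets $\Omega_j\Subset\Omega$ with disjoint closures, shrinking to a point of $\Omega$.

Start with $J^0=J_*$. At stage $j$, apply Proposition 8 to $J^{j-1}$, with $k_0=j$ balls in $\Omega_j$ and $\delta=1/j$. Denote the resulting data by $F_j$, $J^j$ and $\mu_j$. Take $\lambda_j$ so small that, in addition:

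1. $Q[J^j]$ is coercive;
2. $F_j$ and $J^j-J^{j-1}$ have size at most $2^{-j}\delta_0$ in fixed complete translation-invariant metrics for the $C^\infty$ topologies;
3. $\|Q[J^j]-Q[J^{j-1}]\|\le2^{-j}\mu_i^3$ for all $i<j$.

Here $\delta_0>0$ is as small as we wish. Then $F=\sum F_j$ is smooth and small. The structures $J^j$ converge smoothly to the integrable structure $J$ that equals $J_F$ on $\Omega$ and $J_*$ elsewhere.

By condition 3, $\|Q[J]-Q[J^j]\|\le\mu_j^3$ for every $j$. Proposition 8 with $J'=J$ thus provides the solutions $u_{k,j}$ for all $k\le j$.

Near the center of each ball, $J$ is equivalent to a hypersurface $\operatorname{Re}w=|z|^2+\mu_jf$. The lowest-weight part of $f$ is a nonzero harmonic polynomial of bidegree $(2,2)$. Up to a nonzero factor, this is the Chern–Moser tensor at the center [CM]. Hence $J$ is not spherical.

If $(N,H,J_*)$ is the standard sphere, take a Cayley transform as the chart. The image of the graph of $F$, together with the pole, is a smooth closed hypersurface CR equivalent to $(N,H,J)$. For small $\delta_0$ it is $C^\infty$ close to $S$, and hence strictly convex. ∎
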